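\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\def\p{\partial}
\def\ddb{i\partial\bar\partial}
\def\C{{\mathbb C}}
\def\CP{{\mathbb{CP}}}
\def\cE{{\mathcal E}}
\def\Ric{{\rm Ric}}
\def\re{{\rm Re}\,}
\def\ord{{\rm ord}}

\begin{document}
\title{On Hermitian manifolds with positive orthogonal Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Frankel conjectured that $\CP^n$ is the only compact K\"ahler manifold of positive bisectional curvature. This was proved by Mori \cite{Mori} and Siu--Yau \cite{SY}, and Mok \cite{Mok} classified the nonnegative case. If $R(X,\bar X,Y,\bar Y)>0$ is required only for orthogonal $X,Y$, it is no longer evident that any bundle on the manifold is positive. X.X. Chen \cite{Chen} showed that a compact irreducible K\"ahler manifold with this property and with $c_1>0$ is $\CP^n$, provided the K\"ahler--Ricci flow preserves the property. Gu--Zhang \cite{GZ} removed the extra hypotheses and treated the nonnegative case; see also \cite{Wil,FLW}.

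Later work has weakened either the curvature condition or the K\"ahler condition. Ni--Zheng \cite{NZ} introduced the orthogonal Ricci curvature $\Ric^\perp(X)=\Ric(X,\bar X)-H(X)$, where $|X|=1$ and $H$ is the holomorphic sectional curvature. A compact K\"ahler manifold with $\Ric^\perp>0$ is projective and rationally connected \cite{NZ,Ni}, and in dimension three it is $\CP^3$ or the quadric \cite{NWZ}. Other combinations of $\Ric$ and $H$ appear in \cite{CLT}. J. Li \cite{Li} characterized $\CP^n$ and the quadric $Q^n$, in high dimensions, by a $2$-positivity condition on a K\"ahler metric. For Hermitian metrics, Kalafat--Koca \cite{KK} extended Chen's theorem to conformally K\"ahler surfaces, Ustinovskiy \cite{Us} found a flow that preserves positive orthogonal bisectional curvature, and Broder--Tang \cite{BT} proved vanishing theorems.

In this paper we weaken both conditions at once: every compact Hermitian manifold with $\Ric^\perp>0$ is Fano. From now on $(M,h)$ is a compact connected Hermitian manifold of dimension $n\ge2$, $R$ is its Chern curvature, and $\Ric$ is the first Chern--Ricci curvature. We do not assume that $M$ carries any K\"ahler metric. We consider the condition
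\begin{equation}\label{cond}
\Ric(X,\bar X)-\kappa H(X)>0\qquad\text{for all unit vectors }X .
\end{equation}
We first state two results obtained from extremal holomorphic discs.

\begin{theo}\label{thA}
If (\ref{cond}) holds with $0<\kappa\le1$ and $M$ is Moishezon, then $M$ is Fano.
\end{theo}

\begin{theo}\label{thB}
Suppose (\ref{cond}) holds with $0<\kappa\le1$. Let $q$ be a proper holomorphic submersion from an open subset of $M$ onto the unit ball of $\C^d$, $d\ge1$. Suppose that $F=q^{-1}(0)$ is a point or that $-K_M|_F$ is ample. Then some rational curve meets $F$ and is not contained in $F$.
\end{theo}

Together they give the main theorem.

\begin{theo}\label{thC}
If a compact Hermitian manifold satisfies (\ref{cond}) for some $\kappa\in[0,1]$, then it is a projective manifold with ample anticanonical bundle. In particular this holds if $\Ric^\perp>0$. For every $\kappa\notin[0,1]$ there is a projective manifold which is not Fano and has a Hermitian metric satisfying (\ref{cond}).
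\end{theo}

For $1\le k\le n-1$, call the orthogonal bisectional curvature \emph{$k$-positive} if, for every $X\ne0$, the $k$ smallest eigenvalues of the form $Y\mapsto R(X,\bar X,Y,\bar Y)$ on $X^\perp$ have positive sum. The case $k=1$ is Chen's curvature condition. The case $k=n-1$ is $\Ric^\perp>0$, and it follows from each of the others.

\begin{theo}\label{thD}
Let $M$ be a compact Hermitian manifold with $k$-positive orthogonal bisectional curvature. Then $M$ is Fano, and $-K_M\cdot\Gamma\ge n-k+2$ for every rational curve $\Gamma$. Moreover:
\begin{enumerate}
\item if $k=1$, then $M$ is biholomorphic to $\CP^n$;
\item if $k=2$, then $M$ is biholomorphic to $\CP^n$ or $Q^n$;
\item if $2k\le n+1$, then $M$ has Picard number one.
\end{enumerate}
\end{theo}

\begin{rem}\rm
The symmetric metric on $Q^n$, $n\ge3$, is $2$-positive. The product metric on $\CP^m\times\CP^m$, $m\ge2$, is $(m+1)$-positive. So the degree bound and the range in (3) are sharp. By (2), a compact Hermitian threefold with $\Ric^\perp>0$ is $\CP^3$ or $Q^3$.
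\end{rem}

We use no flow. Du--Guo--Xie \cite{DGX} constructed rational curves on Fano manifolds by deforming discs, and Theorem \ref{thB} is modelled on their relative statement. Extremal discs underlie the recent work on Kobayashi's conjecture \cite{OAI,QT} and the construction of rational curves on K\"ahler manifolds by Li--Sun--Wang--Zhou \cite{LSWZ}. From this work we take the scheme of minimizing a disc functional, proving boundary continuity by shrinking the disc, and testing the second variation on frames that are unitary along the boundary. The reflection argument in Section 3 follows Lempert \cite{Le}.

The difficulty here is that (\ref{cond}) with $\kappa=1$ gives positivity only of the \emph{normal} bundle of a disc, and that no closed positive form is available. In Section 3 we eliminate the tangential part of a variation by a reparametrization which is not holomorphic in the parameter. In Section 4 we control it by minimizing a concave function of the energy.

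\section{Holomorphic discs in Hermitian manifolds}

In Sections 2--4 we assume (\ref{cond}) with $0<\kappa\le1$, and fix a lower bound $\epsilon\in(0,1]$ for its left side.

For a real form $\gamma=i\gamma_{j\bar k}dz^j\wedge d\bar z^k$, write $\gamma(X)=\gamma_{j\bar k}X^j\bar X^k$, and $\gamma\cdot\Gamma=\frac1{2\pi}\int_\Gamma\gamma$ for a curve $\Gamma$. Let $\omega$ be the form of $h$ and $\rho=-\ddb\log\det h$. Integrals over plane domains, including areas $\int|f'|^2$, are taken with respect to $\pi^{-1}dx\,dy$. The symbol $\oint_r$ denotes the mean over $|z|=r$, and $\oint=\oint_1$. On the unit disc $\Delta$ put
\[
G(a,z)=\log\Big|\frac{1-\bar az}{z-a}\Big|^2,\qquad G=G(0,\cdot).
\]
Jensen's formula reads $\int G\,v_{z\bar z}=\oint v-v(0)$. For a holomorphic $f:\Delta\to M$ put
\[
f_r(z)=f(rz),\qquad T_\gamma(f)=\int G\,\gamma(f'),\qquad T=T_\omega .
\]

\subsection{On the curvature along curves}

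Let $f$ be a nonconstant holomorphic curve, and let $N$ be the quotient of $f^*TM$ by the line subbundle containing $f'$. Away from the zeros of $f'$, the curvature of $\det N$ is $c_N=\rho(f')+(\log|f'|^2)_{z\bar z}$. Since $(\log|f'|^2)_{z\bar z}\ge-R(f',\bar f',f',\bar f')/|f'|^2$, we have
\begin{equation}\label{basic}
\kappa c_N+(1-\kappa)\rho(f')=\rho(f')+\kappa(\log|f'|^2)_{z\bar z}\ge\epsilon|f'|^2 .
\end{equation}
The last inequality also holds for distributions, because zeros of $f'$ contribute positive masses. For the normalization of a rational curve $\Gamma$ we have $\deg N\le\rho\cdot\Gamma-2$. Hence
\begin{equation}\label{rat}
-K_M\cdot\Gamma=\rho\cdot\Gamma\ge\epsilon\,\omega\cdot\Gamma .
\end{equation}

Replacing $h$ by $e^\varphi h$ subtracts $(n-\kappa)\,\ddb\varphi\,(X)$ from $\rho(X)-\kappa R(X,\bar X,X,\bar X)/|X|^2$. Thus, for any real $\kappa\neq n$, we have the following.

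\begin{lem}\label{conf}
If (\ref{cond}) holds with $\Ric$ replaced by the curvature of some metric on $-K_M$, then it holds for a metric conformal to $h$.
\end{lem}

\subsection{On limits and deformations of discs}

We use four standard facts.

\smallskip\noindent{\bf (a) Small area.} There is $\hbar>0$ such that, if the area $\mathsf A$ of $f$ on a disc $D(a,r)$ is at most $\hbar$, then $|f'|^2\le C\mathsf A/r^2$ on $D(a,r/2)$.

\smallskip\noindent{\bf (b) Gromov compactness} (see \cite{IS} for this and for (a)). Let $f_j$ be discs in a compact Hermitian manifold, with locally bounded areas. Then a subsequence converges to a disc $f$, locally uniformly off a discrete set $Z\subset\Delta$. The graphs converge, as currents and as closed sets, to the graph of $f$ plus $\sum_{z\in Z}\{z\}\times\Gamma_z$. Here each $\Gamma_z$ is a nonzero connected cycle of rational curves through $f(z)$. If $T(f_j)$ is bounded, then $0\notin Z$.

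\smallskip\noindent{\bf (c) Coordinates} \cite[Theorem 1.2]{Fo}. Let $f:\bar\Delta\to M$ be continuous, and holomorphic in $\Delta$. Then $f(z)=\Phi(z,w_0(z))$, where $\Phi$ is holomorphic near $\bar\Delta\times\bar{\mathbb B}$ for a ball $\mathbb B\subset\C^n$, each $\Phi(z,\cdot)$ is an embedding, and $w_0:\bar\Delta\to\mathbb B$ is continuous and holomorphic in $\Delta$. (Trivialize the bundle in the cited theorem and subtract a polynomial approximation of the section.) For closed $\gamma$ we may write $\Phi^*\gamma=\ddb\psi$. Then, for such maps $w$,
\begin{equation}\label{pot}
T_\gamma(\Phi(\cdot,w))=\oint\psi(\zeta,w(\zeta))-\psi(0,w(0)).
\end{equation}

\smallskip\noindent{\bf (d) Frames} \cite{WM}. For any continuous Hermitian metric on $\p\Delta\times\C^l$ there is a bounded holomorphic frame on $\Delta$, with bounded inverse, which is unitary almost everywhere on $\p\Delta$.

\smallskip
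We also need maps that shrink the disc. For $a\in\Delta$ put
\[
p_a(z)=\frac{1+\bar az}{1-\bar az},\qquad P_a=\re p_a>0,\qquad y=1-|a|.
\]
Direct computation gives
\begin{equation}\label{poisson}
P_a\ge\frac1{9y}\ \text{ on }D(a,y/2),\qquad G(a,\cdot)\le CyP_a\ \text{ off }D(a,y/2).
\end{equation}
For small $t>0$, let $\phi_t$ be the inverse of $z\mapsto ze^{tp_a(z)/2}$. It maps $\Delta$ onto $\{G>tP_a\}\Subset\Delta$, and
\begin{equation}\label{shrink}
\phi_t(0)=0,\qquad|\phi_t'(0)|^2=e^{-t},\qquad G\circ\phi_t^{-1}=G-tP_a .
\end{equation}

\subsection{On the second variation}

\begin{lem}\label{second}
Let $\Lambda(z,s)$ be a smooth real function near $\p\Delta\times\{0\}\subset\C^2$, and let $\ell(s)$ be a smooth real function near $0$. On pairs of polynomials $(\phi,b)$ with $\phi(0)=0$, consider
\[
\oint\Lambda(\phi(\zeta),b(\zeta))-\ell(b(0)).
\]
Suppose that $(\phi,b)=(\zeta,0)$ is a local minimum among pairs of any fixed bounded degree. Then for every trigonometric polynomial $\tau$,
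\[
\ell_{s\bar s}(0)\le\oint\Big(\Lambda_{s\bar s}+2\re(\bar\tau\Lambda_{s\bar z})+|\tau|^2\Lambda_{z\bar z}\Big)(\zeta,0).
\]
\end{lem}

\begin{proof}
Let $x$ stand for $z$ or $s$. The first variation gives $\oint\zeta^j\Lambda_x=0$ for $j\ge1$, so $\Lambda_x(\zeta,0)$ has no negative Fourier modes. The same is then true of its tangential derivative $\zeta\Lambda_{xz}-\bar\zeta\Lambda_{x\bar z}$. Hence
\begin{equation}\label{swap}
\oint\zeta^2Q\,\Lambda_{xz}=\oint Q\,\Lambda_{x\bar z}\qquad\text{for every polynomial }Q .
\end{equation}
Write $\tau=\tau_++\bar Q$ on the circle, where $\tau_+$ and $Q$ are polynomials and $\tau_+(0)=0$. Take
\[
\phi=\zeta+s\tau_++\bar s\,\zeta^2Q,\qquad b=s .
\]
Applying $\p_s\p_{\bar s}$ at $s=0$ gives
\begin{align*}
\ell_{s\bar s}(0)\le\oint\Big(&\Lambda_{s\bar s}+2\re(\bar\tau_+\Lambda_{s\bar z})+(|\tau_+|^2+|Q|^2)\Lambda_{z\bar z}\\
&+2\re\big(\zeta^2Q(\Lambda_{sz}+\tau_+\Lambda_{zz})\big)\Big).
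\end{align*}
By (\ref{swap}), the last term may be replaced by $2\re(Q\Lambda_{s\bar z}+Q\tau_+\Lambda_{z\bar z})$. This is the claim.
\end{proof}

\section{Proof of Theorem \ref{thA}}

\begin{prop}\label{nef}
Let $M$ be Moishezon, and let $\alpha$ be a real-analytic closed real $(1,1)$-form with $-\frac\epsilon2\omega\le\alpha-\rho\le\frac\epsilon2\omega$. Then $\alpha$ has nonnegative degree on every curve.
\end{prop}

Note that (\ref{basic}) and (\ref{rat}) hold with $\alpha$ in place of $\rho$ and $\epsilon/2$ in place of $\epsilon$, the term $c_N$ being unchanged. Fix $C_0$ with $\pm\alpha\le C_0\omega$.

\begin{proof}
{\bf Step 1. The functional.} Choose a modification $\mu:\tilde M\to M$ with $\tilde M$ smooth and projective. Choose a very ample effective divisor $L$ whose support contains the exceptional locus. Its linear system gives a closed embedding $u=(u_i)$ of $\tilde M\setminus L$ in an affine space.

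Put $D=\mu_*L$. If $\xi$ is a local equation of $D$, the functions $\xi u_i$ are holomorphic on $M$ by Hartogs' theorem. Hence $\mu^*D=L+E$ with $0\le E\le b_0L$ for some $b_0$, and we can identify $U=M\setminus D$ with $\tilde M\setminus L$.

Put $\lambda=\log(1+|u|^2)$. Then $S=\ddb\lambda$ extends to a K\"ahler form on $\tilde M$. Since $|du|^2\le C|\xi|^{-4}$ locally, we have $\ddb|u|^2\le Ce^{p\lambda}\omega$ with $p=2(1+b_0)$. Using (\ref{rat}), fix $c>0$ and $A\ge1$ such that
\begin{equation}\label{const}
c\,|D\cdot\Gamma|\le\alpha\cdot\Gamma\ \ (\Gamma\text{ rational}),\qquad
\mu^*\alpha+AS\ge\mu^*\omega+S,\qquad A\ge\frac{4npC_0}\epsilon .
\end{equation}
Let $0<\delta\le1$. Constants $C$ below do not depend on $\delta$. Put $\Psi=A\lambda+\delta|u|^2$ and $\gamma=\alpha+\ddb\Psi$. On $U$,
\begin{equation}\label{gam}
\omega+\delta\,\ddb|u|^2\le\gamma\le\varrho\,\omega,\qquad\varrho=Ce^{p\lambda}.
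\end{equation}

Consider discs $f:\Delta\to M$ with $f'(0)\ne0$ and $f^{-1}(D)$ finite. Let $\tilde f$ be the lift to $\tilde M$. Let $\nu_L(z),\nu_E(z)$ be the multiplicities of $\tilde f^*L,\tilde f^*E$ at $z$, and put $\deg f=\sum\nu_L(z)$. Note that
\begin{equation}\label{ord}
\nu_L+\nu_E=\ord(\xi\circ f),\qquad\nu_E=\min_i\{\ord(\xi\circ f),\ \ord((\xi u_i)\circ f)\}.
\end{equation}
Define
\begin{gather*}
I(f)=\lim_{r\to1}\Big(T_\alpha(f_r)+A\oint_r\lambda\circ f\Big),\qquad\|f\|^2=\lim_{r\to1}\oint_r|u\circ f|^2,\\
\Pi(f)=\delta\deg f+\sum_z\min(\delta,cG(z))\,\nu_E(z),\\
J_\delta(f)=I(f)+\delta\|f\|^2+\Pi(f)-\kappa\log|f'(0)|^2 .
\end{gather*}
Here $\|f\|$ is the $H^2$ norm of $B_f\cdot(u\circ f)$, where $B_f$ is the Blaschke product with divisor $\tilde f^*L$. By Jensen's formula, the limit $I(f)$ exists in $(-\infty,\infty]$, and for every $r<1$,
\begin{equation}\label{split}
I(f)=I(f_r)+\int\min(G,G(r))\,(\mu^*\alpha+AS)(\tilde f')-A\sum_z\min(G(z),G(r))\,\nu_L(z).
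\end{equation}
Let $j(\delta)=\inf J_\delta$. A fixed small disc in $U$ shows that $j(\delta)\le C$.

\medskip\noindent{\bf Step 2. A minimizer exists.} If $I(f)$ is finite, so is $T(f)$, by (\ref{split}). Put $t=\delta/4A$, and choose $r$ with $t\le G(r)\le2t$ and $\oint_r|f'|^2\le CT(f)/t^2$. By (\ref{basic}),
\[
T_\alpha(f_r)-\kappa\log|f'(0)|^2\ge\tfrac\epsilon2T(f_r)-\kappa\log\oint_r|f'|^2 .
\]
Combining this with (\ref{const}) and (\ref{split}), we get
\begin{equation}\label{coer}
J_\delta(f)\ge\tfrac\epsilon4T(f)+\int\min(G,t)\,S(\tilde f')+\tfrac\delta2\deg f+\delta\|f\|^2-2\log\tfrac1\delta-C .
\end{equation}

Let $f_j$ be a minimizing sequence. Then $T(f_j)$, $\deg f_j$, $\|f_j\|$ and the local areas of $\tilde f_j$ are bounded. Since $I\ge-C_0T$, the numbers $|f_j'(0)|$ are bounded away from zero. Apply (b) in $\tilde M$, obtaining a limit $\tilde f$ and cycles $\Gamma_z$. Since $T(f_j)$ is bounded, a cycle at $z=0$ is contracted by $\mu$. So $f_j\to f=\mu\tilde f$ uniformly near $0$.

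Passing to limits of $B_{f_j}$ and $B_{f_j}\cdot(u\circ f_j)$ shows that $f(\Delta)\not\subset D$ and $\|f\|\le\liminf\|f_j\|$. The divisors $\tilde f_j^*L$ converge on $\Delta$ to $\tilde f^*L+\sum(L\cdot\Gamma_z)[z]$, and likewise for $E$. In particular $Z$ and $f^{-1}(D)$ are finite. By (\ref{split}), $I(f_j)\ge I((f_j)_r)-AG(r)\deg f_j$. Let $j\to\infty$ for generic $r$, and then let $r\to1$. We find that $\liminf J_\delta(f_j)-J_\delta(f)$ is at least
\[
\sum_{z\in Z}\Big(G(z)\,\alpha\cdot\mu_*\Gamma_z+\delta L\cdot\Gamma_z+\min(\delta,cG(z))\,E\cdot\Gamma_z\Big),
\]
where the first term is read as $0$ at $z=0$. Since $L\cdot\Gamma_z>0$, the last two terms add up to at least $\min(\delta,cG(z))\,D\cdot\mu_*\Gamma_z$. So every summand is nonnegative by (\ref{const}), and $f$ is a minimizer.

\medskip\noindent{\bf Step 3. The minimizer extends across the circle.} Let $\hat\Psi$ be a smooth function on $\Delta$ that equals $\Psi\circ f$ on an annulus $r_0<|z|<1$. Put $g=\alpha(f')+\hat\Psi_{z\bar z}$, so that $g=\gamma(f')\ge0$ on the annulus. Then
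\[
I(f)+\delta\|f\|^2=\hat\Psi(0)+\int Gg .
\]
For $f\circ\phi_t$ the same formula holds with $(G-tP_a)_+$ in place of $G$, and $\Pi$ does not increase. Minimality and (\ref{shrink}) give $\int\min(G,tP_a)\,g\le\kappa t$. Letting $t\to0$, we obtain $\int P_ag\le\kappa$ for all $a\in\Delta$.

The functions $P_a$ are uniformly bounded on $|z|\le r_0$. So (\ref{gam}), (\ref{poisson}) and the mean value inequality give $|(u\circ f)'(a)|^2=O(1/(1-|a|))$. Thus $f$ extends continuously to $\bar\Delta$, with $f(\p\Delta)\subset U$.

Use the coordinates (c), with $\Phi^*\alpha=\ddb\psi$, and put $\Theta=\psi+\Psi\circ\Phi$. Near the graph of $w_0|_{\p\Delta}$, this function is real-analytic and strictly plurisubharmonic in $w$. Let $Q$ be a polynomial that has no zeros on $\p\Delta$, vanishes to second order at $0$, and vanishes to order $2\,\ord_z(\xi\circ f)$ or more at each $z\in f^{-1}(D)$. For polynomial $v$ and small $s$, the variation $w_0+sQv$ leaves $f(0)$, $f'(0)$ and $\Pi$ unchanged, by (\ref{ord}) and Rouch\'e's theorem. By (\ref{pot}), $\oint Q\,\Theta_w\cdot v=0$.

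Hence $\Theta_w(\zeta,w_0(\zeta))$ is the boundary value of a map $\eta$ that is holomorphic on an inner annulus and continuous up to $\p\Delta$. The map $(z,w_0,\eta)$ sends $\p\Delta$ into
\[
\{(z,w,\eta):\ |z|=1,\ \eta=\Theta_w(z,w)\}\subset\C^{2n+1}.
\]
This is a real-analytic submanifold of real dimension $2n+1$. It is totally real, because $\Theta_{w\bar w}$ is invertible. By Schwarz reflection, $w_0$ and $f$ extend holomorphically past $\p\Delta$.

\medskip\noindent{\bf Step 4. Second variation.} First replace $f$ by $f\big(\frac{z+a}{1+\bar az}\big)$. The boundary means in $J_\delta$ are harmonic in $a$. Near $a=0$, the term $\Pi$ is bounded above by a harmonic function of $a$, with equality at $a=0$: in each minimum, keep the entry that is smaller at $a=0$. Applying $\p_a\p_{\bar a}$ gives $\alpha(f')+\kappa(\log|f'|^2)_{z\bar z}\le2\kappa$ at the origin. So
\begin{equation}\label{der}
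|f'(0)|^2\le4/\epsilon .
\end{equation}

Let $Z_0=\{z\in f^{-1}(D):cG(z)\le\delta\}$. Let $B$ be the Blaschke product with a zero of order $2\,\ord_z(\xi\circ f)$ at each $z\in Z_0$. Then
\begin{equation}\label{bl}
-\log|B(0)|^2\le C\delta\deg f .
\end{equation}
Let $Y=\Phi_wv$ be a holomorphic section of $f^*TM$ near $\bar\Delta$. Put $V=zBY$ and $\mathsf F(z,s)=\Phi(z,w_0+szBv)$. Compare $f$ with the discs $\mathsf F(\phi,b)$, for $(\phi,b)$ as in Lemma \ref{second}.

For $z_0\in Z_0$, the new disc has at $\phi^{-1}(z_0)$ the multiplicities $\nu_L,\nu_E$ that $f$ has at $z_0$. Its other intersections with $D$ have the same total multiplicity as before. Each unit of that multiplicity contributes at most $\delta$ to $\Pi$, and exactly $\delta$ in the case of $f$. Also, by Jensen's formula,
\[
G(\phi^{-1}(z_0))=\oint\log|\phi-z_0|^2-\log|z_0|^2,\qquad\log|\phi'(0)|^2=\oint\log|\phi|^2 .
\]
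Therefore $J_\delta(\mathsf F(\phi,b))\le{\rm const}+\oint\Lambda(\phi,b)-\ell(b(0))$, with equality at $(\zeta,0)$, where
\begin{align*}
\Lambda(z,s)&=\Theta(z,w_0+szBv)-\kappa\log|z|^2+c\sum_{z_0\in Z_0}\nu_E(z_0)\log|z-z_0|^2,\\
\ell(s)&=\kappa\log|f'(0)+sV'(0)|^2 .
\end{align*}
Near the circle, $\ddb\Lambda=\mathsf F^*\gamma$. Lemma \ref{second} now gives $\ell_{s\bar s}(0)\le\oint\gamma(V+\tau f')$ for all trigonometric polynomials $\tau$. Take the infimum over $\tau$ and use (\ref{gam}). In terms of the quotient metric of $N$,
\[
\kappa|B(0)|^2\,|Y(0)|_N^2\le|f'(0)|^2\oint\varrho\,|Y|_N^2 .
\]

By lifting and dilation, this holds for all bounded holomorphic sections of $N$. Apply it to a frame $e_1,\dots,e_{n-1}$ given by (d), unitary on $\p\Delta$ for $\varrho\,|\cdot|_N^2$. Jensen's formula, (\ref{der}) and (\ref{bl}) give
\begin{align*}
\int Gc_N&=\log|e_1\wedge\dots\wedge e_{n-1}|^2(0)+(n-1)\oint\log\varrho\\
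&\le C+C\delta\deg f+np\oint\lambda\circ f .
\end{align*}
From $J_\delta(f)\le C$ and (\ref{der}) we get $T_\alpha(f)+A\oint\lambda\circ f\le C$. Hence $T_\alpha(f)\le C$ and $A\oint\lambda\circ f\le C+C_0T(f)$. Now (\ref{basic}) and the choice of $A$ yield
\[
\tfrac\epsilon2T(f)\le\kappa\int Gc_N+(1-\kappa)T_\alpha(f)\le C+C\delta\deg f+\tfrac\epsilon4T(f).
\]
So $T(f)\le C+C\delta\deg f$.

\medskip\noindent{\bf Step 5. A uniform bound.} For the minimizer of $J_\delta$ we have $j(\delta)\ge-C_0T(f)-C$ and $j(\delta/2)\le j(\delta)-\frac\delta2\deg f$. With Step 4, this gives a constant $C_1$ such that
\[
-j(\delta)\le C_1+C_1\big(j(\delta)-j(\delta/2)\big).
\]
So $x_l=-j(2^{-l})-C_1$ satisfies $x_{l+1}\ge(1+1/C_1)x_l$. By (\ref{coer}), $x_l$ is bounded above by a linear function of $l$. Hence $x_l\le0$ for all $l$. Let $\delta\to0$. For every nonconstant $f$ holomorphic near $\bar\Delta$ with $f(\p\Delta)\subset U$, we obtain
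\begin{equation}\label{discineq}
T_\alpha(f)+A\oint\lambda\circ f\ge\kappa\log|f'(0)|^2-C_1 .
\end{equation}

\medskip\noindent{\bf Step 6. From discs to curves.} Suppose $\alpha$ has negative degree on an irreducible curve, which may lie in $D$. Choose a curve in $\tilde M$ mapping onto it, and a surface through that curve not contained in $L$. After resolving, we have a smooth projective surface $Y$, a map $\sigma:Y\to M$ with $\sigma(Y)\not\subset D$, and a smooth connected curve $\Gamma\subset Y$ with $\int_\Gamma\sigma^*\alpha<0$.

Choose a general, sufficiently ample curve $\Gamma'\subset Y$, and a pencil of curves $\Gamma_t$, smooth for small $t\ne0$, with $\Gamma_0=\Gamma+\Gamma'$ nodal. Let $\mathcal N$ be a thin tubular neighbourhood of $\Gamma$, chosen so that $\p\mathcal N$ meets $\Gamma'$ transversally, away from $\sigma^{-1}(D)$, and
\[
\int_\Gamma\sigma^*\alpha+C_0\int_{\Gamma'\cap\mathcal N}\sigma^*\omega<0 .
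\]
Put $\Omega_t=\Gamma_t\cap\mathcal N$. Take $x_t\in\Omega_t$ tending to a point $x_0\in\Gamma\setminus\Gamma'$ at which $\sigma|_\Gamma$ is an immersion. Let $G_t$ be the Green function of $\Omega_t$, normalized like $G$.

Let $m_t$ be the maximum of $G_t(x_t,\cdot)$ on a small circle of fixed size about $x_t$. Outside the circle, $G_t(x_t,\cdot)\le m_t$. Inside, $G_t(x_t,\cdot)\le m_t-\log|z|^2$ in a coordinate $z$ centred at $x_t$. A compact Riemann surface with finitely many punctures carries no nonconstant positive superharmonic function. Therefore $m_t\to\infty$, and $G_t(x_t,\cdot)/m_t\to1$ locally uniformly on $\Gamma\setminus(\Gamma'\cup\{x_0\})$. By the choice of $\mathcal N$,
\begin{equation}\label{minus}
\int_{\Omega_t}G_t(x_t,\cdot)\,\sigma^*\alpha\longrightarrow-\infty .
\end{equation}

Let $\varpi:\Delta\to\Omega_t$ be the universal covering with $\varpi(0)=x_t$, and put $f=\sigma\circ\varpi$. By the Schwarz lemma, $|f'(0)|$ is bounded below independently of $t$. Myrberg's formula states that $G_t(x,\varpi(z))=\sum_{\varpi(a)=x}G(a,z)$. It shows that $2\pi T_\alpha(f)$ is the integral in (\ref{minus}), and that $\oint_rG_t(x,\varpi)\to0$ as $r\to1$.

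The function $\lambda\circ\sigma$ is subharmonic on $\Omega_t$ apart from finitely many logarithmic poles, and it is bounded on $\p\Omega_t$ uniformly in $t$. So it is at most $C$ plus a finite sum of functions $G_t(x,\cdot)$. Thus $\limsup_{r\to1}\oint_r\lambda\circ f\le C$. Applying (\ref{discineq}) to $f_r$ and letting $r\to1$ gives $T_\alpha(f)\ge-C$, uniformly in $t$. This contradicts (\ref{minus}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
Approximate $\det h$ in $C^2$ by a real-analytic metric on $-K_M$, with curvature $\alpha$. By Proposition \ref{nef}, $-K_M$ has nonnegative degree on every curve. By Villalobos-Paz \cite[Corollary 1.3]{VP}, a nonprojective Moishezon manifold contains a rational curve $\Gamma$ with $-[\Gamma]\in\overline{NE}(M)$. For such a curve we would have $-K_M\cdot\Gamma\le0$, contrary to (\ref{rat}). So $M$ is projective.

Now apply Proposition \ref{nef} to $\alpha-t\theta$, where $\theta$ is a Fubini--Study form and $t>0$ is small. It follows that $-K_M$ is the sum of a nef class and an ample class, hence ample.
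\end{proof}

\section{Proof of Theorem \ref{thB}}

Assume that every rational curve meeting $F$ lies in $F$. For a disc $f$ with $f(0)\in F$, put $\mathsf w(f)=(q\circ f)'(0)\in\C^d$. We shall reach a contradiction from a variational problem depending on a large integer $m$. Constants $C$ do not depend on $m$.

\medskip\noindent{\bf Step 1. A Schwarz lemma.} A bound on the area of $f$ gives a bound on $|\mathsf w(f)|$. Indeed, take a sequence of bounded area and apply (b). The fibre of the limit graph over $z=0$ is a point or a connected union of rational curves. It meets $F$, so it lies in $F$. Hence a subsequence maps a fixed smaller disc into the domain of $q$, and Cauchy's estimate applies.

If $G(r)=\eta T(f)$, then $f_r$ has area at most $1/\eta$. So for each $\eta>0$,
\begin{equation}\label{schwarz}
\log|\mathsf w(f)|^2\le\eta T(f)+C_\eta .
\end{equation}

\medskip\noindent{\bf Step 2. The functional.} Put $\Sigma_b=\{G\le b/m\}$. We claim that there is a constant $K$, with $\rho+K\omega\ge2\omega$, such that for every disc $f$,
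\begin{equation}\label{layer}
\int P\,\Big(\rho(f')+(K\mathbf 1_{\Sigma_1}-\epsilon)|f'|^2\Big)\ge
\begin{cases}-Cm,&P=P_a,\\-\kappa\log m^2-C,&P=G.\end{cases}
\end{equation}

To see this, put $v=\log(1+m^2|z|^{2m}+|f'|^2)-\log m^2$. Up to a constant, this is the logarithm of the squared norm of the holomorphic section $(1,mz^m,f')$. As in (\ref{basic}), it follows that
\[
\rho(f')+\kappa v_{z\bar z}\ge\epsilon|f'|^2-C(1+m^2|z|^{2m}).
\]
Let $\beta=\beta_0(mG)$, where $\beta_0$ is a smooth cutoff equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Multiply the inequality by $\beta P$ and integrate by parts. On the support of $d\beta$ we have $|v|\le C+|f'|^2/m^2$ and, by Harnack's inequality, $|(\beta P)_{z\bar z}|\le Cm^2P$. Hence
\[
\int\beta P\,v_{z\bar z}\le C\int_{\Sigma_1}P\,(m^2+|f'|^2),
\]
with the additional term $-v(0)\le\log m^2$ on the right when $P=G$. The integrals of $m^2P$ over $\Sigma_1$ and of $P(1+m^2|z|^{2m})$ over $\Delta$ are $O(m)$ for $P=P_a$ and $O(1)$ for $P=G$. The remaining errors are at most $C\int_{\Sigma_1}P|f'|^2$. This proves (\ref{layer}).

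Fix a smooth function $\chi\ge0$ on $[0,\infty)$, supported in some interval $[0,b]$, with $\chi(t)=Kt$ on $[0,1]$ and $\chi'\ge-\epsilon/2$ everywhere. Take $m\ge b$ and put $\chi_m=m^{-1}\chi(mG)$. Choose a function $\varphi$ on $F$ with $\rho|_F+\ddb\varphi\ge\omega|_F/C$. Define
\[
\cE(f)=\int\big(G\rho(f')+\chi_m|f'|^2\big)+\kappa\log m^2-\varphi(f(0))+C_2 .
\]
The integrand is at least $G|f'|^2$ on $\Sigma_1$. By (\ref{layer}), we can fix $C_2$, independent of $m$, so that
\begin{equation}\label{Elow}
\cE(f)\ge1+\epsilon T(f).
\end{equation}
Among discs with $f(0)\in F$ and $\mathsf w(f)\ne0$, we minimize
\[
\cE(f)+\log\cE(f)-m\log|\mathsf w(f)|^2 .
\]
By (\ref{schwarz}) and (\ref{Elow}), along a minimizing sequence $T$ is bounded and $|\mathsf w|$ is bounded away from zero. Apply (b). There is no cycle at $z=0$, and the other cycles contribute nonnegatively to $\cE$ by (\ref{rat}). Since the integrand is nonnegative near $\p\Delta$, the limit $f$ is a minimizer. Write $\cE$ and $\mathsf w$ for its values.

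\medskip\noindent{\bf Step 3. Area of the minimizer.} Comparison with $f\circ\phi_t$ gives $\cE-\cE(f\circ\phi_t)\le mt$. Divide by $t$ and let $t\to0$, using (\ref{shrink}) and monotone convergence on $\Sigma_1$. We get
\[
\int P_a\big(\rho(f')+\chi'(mG)|f'|^2\big)\le m .
\]
Since $\chi'(mG)\ge K\mathbf 1_{\Sigma_1}-\epsilon/2$, (\ref{layer}) yields
\begin{equation}\label{bal}
\int P_a|f'|^2\le Cm\qquad\text{for all }a\in\Delta .
\end{equation}
In particular the total area is at most $Cm$. By (\ref{poisson}), the area of $D(a,y/2)$ is at most $Cmy$, where $y=1-|a|$. By (a), $|f'(a)|^2\le Cm/y$ for small $y$. So $f$ extends continuously to $\bar\Delta$, and we may use the coordinates (c).

\medskip\noindent{\bf Step 4. A frame bounded on $\Sigma_b$.} Put $\mathcal U(a)=\int G(a,\cdot)|f'|^2$. For $a\in\Sigma_b$, let $r(a)$ be the largest $r\le y/2$ such that $D(a,r)$ has area at most $\hbar$.

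By (\ref{poisson}) and (\ref{bal}), the complement of $D(a,y/2)$ contributes at most $C$ to $\mathcal U(a)$. The disc $D(a,y/2)$ has area at most $C$, and on it $G(a,z)\le2\log(3y/|z-a|)$. By (a), $|f'|\le C/r(a)$ on $D(a,r(a)/2)$. Therefore
\[
\mathcal U(a)\le C+C\log(y/r(a)),\qquad a\in\Sigma_b .
\]

Among the points of $\Sigma_b$ with $r(a)<y/2$, choose $a_1,a_2,\dots$ successively, so that the discs $D(a_j,r(a_j))$ are disjoint. At each stage take a radius at most twice the infimum of those still available; the infimum is positive because the area is finite. Each disc has area $\hbar$, so the process stops after at most $Cm$ steps. Every point of $\Sigma_b$ with $r(a)<y/2$ then satisfies $|a-a_j|\le3r(a)$ for some $j$. Hence the Blaschke product $B$ with zeros $a_j$ satisfies $|B(a)|\le3r(a)/y$ on $\Sigma_b$. Thus
\[
\mathcal U\le C-C\log|B|\ \text{ on }\Sigma_b,\qquad-\log|B(0)|^2=\sum G(a_j)\le C .
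\]

Let $e_1,\dots,e_n$ be a frame of $f^*TM$ given by (d), unitary on $\p\Delta$. Jensen's formula gives $\log|e_1\wedge\dots\wedge e_n|^2(0)=T_\rho(f)$. For a suitable $C$, the function $\log|e_i|^2-C\mathcal U$ is subharmonic and bounded above, with nonpositive boundary values almost everywhere. So $\log|e_i|^2\le C\mathcal U$.

Make a constant unitary change of frame, so that $e_1(0),\dots,e_{n-d}(0)$ span $T_{f(0)}F$. Put $Y_i=B^le_i$, with $l$ a large integer independent of $m$. Then $|Y_i|\le C$ on $\Sigma_b$. Define
\[
\|V\|^2=\oint|V|^2+\int_{\Sigma_b}\big(m+m^{-1}|f'|^2\big)|V|^2 .
\]
We have obtained
\begin{equation}\label{frame}
\|Y_i\|\le C,\qquad T_\rho(f)\le\log|Y_1\wedge\dots\wedge Y_n|^2(0)+C .
\end{equation}

\medskip\noindent{\bf Step 5. Second variation.} Let $V=\Phi_wv$, with $v$ holomorphic near $\bar\Delta$ and $V(0)\in TF$. Put $f_s=\Phi(\cdot,w_0+sv+c(s))$. Here $c(s)=O(s^2)$ is holomorphic in $s$, independent of $z$, and chosen so that $f_s(0)\in F$; we take $c=0$ if $V(0)=0$. Since $f$ has finite area, $\cE(f_s)$ is smooth in $s$.

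The vectors $\nabla_sf_s'$ and $\nabla_zV$ differ by a torsion term. So at $s=0$,
\[
\p_s\p_{\bar s}|f_s'|^2\le2|\nabla_zV|^2+C|f'|^2|V|^2\le2(|V|^2)_{z\bar z}+C|f'|^2|V|^2 .
\]
Since $\chi_m=KG$ near $\p\Delta$ and $|(\chi_m)_{z\bar z}|\le Cm$, we have
\[
\int\chi_m(|V|^2)_{z\bar z}\le K\oint|V|^2+Cm\int_{\Sigma_b}|V|^2 .
\]
Together with (\ref{pot}) and the choice of $\varphi$, this gives
\[
\cE_{s\bar s}\le C\|V\|^2-|V(0)|^2/C .
\]

The vector $\mathsf w(f_s)$ is holomorphic in $s$. Split its derivative into components $\dot{\mathsf w}^\parallel$ and $\dot{\mathsf w}^\perp$, parallel and orthogonal to $\mathsf w$. Minimality gives
\[
\Big(1+\frac1\cE\Big)|\cE_s|=m\frac{|\dot{\mathsf w}^\parallel|}{|\mathsf w|},\qquad
\Big(1+\frac1\cE\Big)\cE_{s\bar s}\ge\frac{|\cE_s|^2}{\cE^2}+m\frac{|\dot{\mathsf w}^\perp|^2}{|\mathsf w|^2}.
\]
Since $\cE\ge1$, we conclude that
\begin{equation}\label{stab}
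|V(0)|^2+\frac{m^2}{\cE^2}\,\frac{|\dot{\mathsf w}^\parallel|^2}{|\mathsf w|^2}+m\frac{|\dot{\mathsf w}^\perp|^2}{|\mathsf w|^2}\le C\|V\|^2 .
\end{equation}
By dilation and dominated convergence, (\ref{stab}) extends to bounded holomorphic $v$.

For $i\le n-d$, take $V=Y_i$; this gives $|Y_i(0)|\le C$. For $i>n-d$, take $V=zY_i$, for which $\dot{\mathsf w}=dq(Y_i(0))$. These $d$ vectors have components at most $C\cE|\mathsf w|/m$ along $\mathsf w$, and at most $C|\mathsf w|$ orthogonal to it. So (\ref{frame}) gives
\[
T_\rho(f)+\log m^2\le d\log|\mathsf w|^2+2\log\cE+C .
\]

By (\ref{bal}), $\int\chi_m|f'|^2\le C$. Since $\kappa\le1$, it follows that $\cE\le T_\rho(f)+\log m^2+C$. Using (\ref{schwarz}) with $\eta=\epsilon/2d$, and then (\ref{Elow}), we get
\[
\cE\le\tfrac12\cE+2\log\cE+C .
\]
Thus $\cE\le C$. Then $T(f)\le C$, so $T_\rho(f)\ge-C$. The definition of $\cE$ now gives $\kappa\log m^2\le C$, which is false for large $m$. \qed

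\section{Proof of Theorems \ref{thC} and \ref{thD}}

Call two points of $M$ equivalent if they are equal or are joined by a chain of rational curves. The next lemma is an instance of Campana's quotient theorem \cite{Ca2}. We include the argument to make clear that it uses (\ref{rat}) and no K\"ahler hypothesis.

\begin{lem}\label{quot}
Suppose (\ref{rat}) holds. Then some equivalence class $F$ is a Moishezon manifold which either equals $M$ or is a fibre of a proper submersion from an open subset of $M$ onto a ball of positive dimension.
\end{lem}

\begin{proof}
The cycles with rational components form a closed analytic subset of the Barlet space of curves \cite{Bar}. On each of its countably many irreducible components, the area is bounded by (\ref{rat}). So these components are compact, by Bishop's theorem. We keep those that contain a reduced irreducible curve; all their members are connected. It follows that the equivalence relation is a countable union of compact analytic subsets of $M\times M$.

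By Campana \cite{Ca1} and Fujiki \cite{Fu}, for a compact irreducible subvariety of the Barlet space of $M$ whose general member is irreducible, the projection from the graph to $M$ is a Moishezon morphism. So in each of our families, the members that meet a given Moishezon subvariety are parametrized by a Moishezon space. Their union is Moishezon, since a family of rational curves over a Moishezon base has Moishezon total space. By induction on the length of chains, every class is a countable union of Moishezon subvarieties. By Baire's theorem, a class which is a connected compact manifold is Moishezon.

Consider irreducible compact analytic sets $\mathcal T\subset\mathcal B\times M$ that project onto both factors and whose fibres over $\mathcal B$ each lie in one class. The diagonal of $M\times M$ is an example. Choose one whose general fibre has maximal dimension $e$. After normalization, Stein factorization and flattening, we may assume that $\mathcal B$ is a subvariety of the Barlet space, with members $F_x$, that the general member is reduced and irreducible, and that $\mathcal T$ is the graph.

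The induced equivalence relation on $\mathcal B$ is a countable union of irreducible compact analytic sets $\mathcal Q\subset\mathcal B\times\mathcal B$. Suppose some $\mathcal Q$ dominates the first factor and $\dim\mathcal Q>\dim\mathcal B$. Then the sets $\bigcup_{(x,x')\in\mathcal Q}F_x$, indexed by $x'$, form a family of the above kind with fibres of dimension greater than $e$. This is impossible. So a very general $F_x$ is equivalent to only countably many members.

In particular $\mathcal T\to M$ has finite fibres over the points of such an $F_x$. It also has degree one, since otherwise a dense open subset of $F_x$ would be covered by countably many intersections of dimension less than $e$ with other members. By Zariski's main theorem, $\mathcal T\to M$ is an isomorphism over a neighbourhood of $F_x$. For very general $x$, we thus obtain a proper submersion from a neighbourhood of $F=F_x$ onto a neighbourhood of $x$ in $\mathcal B$. A rational curve that meets $F$ without lying in it would meet uncountably many members. So $F$ is a class.
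\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
For $\kappa=0$ this is Kodaira's embedding theorem. Let $0<\kappa\le1$, and take $F$ from Lemma \ref{quot}. Its normal bundle is trivial, so $K_F=K_M|_F$.

If $\dim F=1$, then $F$ is a rational curve and $-K_M|_F$ is ample. Suppose $\dim F\ge2$. Holomorphic sectional curvature does not increase on passing to a submanifold, and $\rho|_F$ is the curvature of a metric on $-K_F$. So by Lemma \ref{conf}, $F$ has a metric satisfying (\ref{cond}). By Theorem \ref{thA}, $-K_M|_F$ is ample.

If $F\ne M$, then Theorem \ref{thB} applies, also when $F$ is a point. It gives a rational curve that leaves the class $F$, which is absurd. So $M=F$, and $M$ is Fano.

It remains to give the examples. For $\kappa>1$, take $n>2\kappa$. Let $M$ be the product of a compact curve with $H=-1$ and $\CP^{n-1}$ with $H=b>0$. If the first component of a unit vector has squared length $x$, then
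\[
\Ric-\kappa H=x(\kappa x-1)+b(1-x)\big(\tfrac n2-\kappa(1-x)\big).
\]
For large $b$ this is positive on $0\le x\le1$.

For $\kappa<0$, take the Hirzebruch surface $\mathbb F_2$. It has a metric with $H>0$ \cite{Hi}. Its anticanonical bundle is globally generated, hence semipositive, but it is not ample. Lemma \ref{conf} gives a metric satisfying (\ref{cond}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thD}]
Since $\Ric^\perp>0$, $M$ is Fano by Theorem \ref{thC}. Let $f:\CP^1\to M$ be the normalization of a rational curve $\Gamma$. Write $N=\bigoplus\mathcal O(a_i)$ with $a_1\le\dots\le a_{n-1}$.

The bundle $\bigoplus_{i\le k}\mathcal O(a_i)$ is a quotient of $f^*TM$. The orthogonal complement of the kernel has rank $k$ and is orthogonal to $f'$. Curvature does not decrease in quotients, so $k$-positivity gives $a_1+\dots+a_k\ge1$. Then $a_i\ge1$ for $i\ge k$, and therefore
\[
-K_M\cdot\Gamma\ge2+\deg N\ge2+1+(n-1-k)=n-k+2 .
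\]

Let $\iota$ be the least anticanonical degree of a rational curve on a Fano $n$-fold. If $\iota\ge n+1$, the manifold is $\CP^n$ \cite{CMS}. If $\iota\ge n$, it is $\CP^n$ or $Q^n$ \cite{Mi,DH}. If $\iota>n/2+1$, it has Picard number one \cite{Wis}. These three results give (1), (2) and (3).
\end{proof}

\section{Future problems}

We have not settled the following questions.
\begin{enumerate}
\item Does Theorem \ref{thC} hold for a Hermitian metric with $\Ric^\perp\ge0$ everywhere and $\Ric^\perp>0$ at one point? Our proof uses strict positivity to bound areas. Nonnegativity alone is not enough: the product in Section 5 has $\Ric^\perp\ge0$ when $n\geq3$ and $b$ is large.
\item By Theorem \ref{thD}, a manifold with $\Ric^\perp>0$ is Fano and has no rational curve of anticanonical degree less than three. Does every such Fano manifold carry a Hermitian metric with $\Ric^\perp>0$?
\item When $k=1$, does the flow of \cite{Us} converge, after rescaling, to a Fubini--Study metric? This would remove the use of \cite{CMS} in that case.
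\end{enumerate}

\end{document}
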